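\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\MF}{\operatorname{MF}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

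\begin{document}

\title{Open FJRW theory in all genera and mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct open FJRW theory in every genus for every Landau-Ginzburg model $(\C^n,W,G)$ with $W$ real. No concavity is assumed, and broad insertions are allowed in the interior and on the boundary. The invariants satisfy a quantum master equation and are unique up to wall-crossing. For Fermat polynomials of any rank and any admissible group, we prove that the disk invariants recover the Calabi-Yau category of matrix factorizations of the Berglund-H\"ubsch mirror.
\end{abstract}

\maketitle

\section{Introduction}

Gross, Kelly and Tessler showed in \cite{GKT1} that the open $r$-spin disk invariants of Buryak, Clader and Tessler \cite{BCT1,BCT2} assemble into the mirror of the Landau-Ginzburg model $(\C,x^r,\mu_r)$. In \cite{GKT2} they did the same for $x^r+y^s$. These results suggest that every model $(\C^n,W,G)$ has an open enumerative theory which extends the closed theory of Fan, Jarvis and Ruan \cite{FJR}, and from which its mirror can be read off.

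For most models, however, no open invariants have been defined. The existing constructions count zeros of sections of vector bundles. They cover certain Fermat polynomials on disks \cite{BCT2,GKT2,TZ1}, the polynomial $x^r$ on cylinders \cite{TZ2}, and the case $r=2$ in all genera \cite{PST,Tes}. In general the spin bundles have holomorphic sections, and one needs a virtual class. The lack of such a class is identified as the missing foundation of the subject in \cite[\S3]{GKT3}; see also the introduction of \cite{TZ2}.

We construct this class whenever $W$ has real coefficients. This includes all invertible polynomials, and every pair $(W,G)$ can be deformed to a real one. The boundary condition is the real locus $\R^n$, together with its translates by diagonal symmetries. Internal marked points carry insertions from the FJRW state space $H$, in which these real loci have a total class $\ch$. Boundary marked points carry insertions from a finite-dimensional space $A$ built from the cohomology of real Milnor fibres, which has a non-degenerate copairing $\eta$. We write $\hM$ for the compact moduli space of graded $W$-spin surfaces with a collar attached along its boundary, and $\delta$ for the orientation line of the $\dbar$-operator on the trivial bundle.

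\begin{thm}\label{thm:A}
Let $W$ be a real non-degenerate quasi-homogeneous polynomial in $n$ variables, and let $G$ be an admissible group of diagonal symmetries. For every genus and every number of boundary components there are closed $\delta^{\otimes n}$-valued forms
\[
\Omega(a_1,\dots,a_k;\alpha_1,\dots,\alpha_l),\qquad a_i\in A,\quad \alpha_i\in H,
\]
on $\hM$. They are multilinear, equivariant under relabelling, multiplicative under disjoint union, and have the following properties.
\begin{enumerate}[(a)]
\item On a face with a boundary node, $\Omega$ equals the form of the normalized surface with $\eta$ inserted.
\item On a face with a contracted boundary, the sum of $\Omega$ over the gradings of that boundary equals the form of the normalized surface with $\ch$ inserted.
\item At an internal node, the average of $\Omega$ over all gluings is cohomologous to the form of the normalized surface with the copairing of $H$ inserted.
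\item On closed surfaces with narrow markings, $\Omega$ represents the FJRW class, up to its conventional sign.
\item If the markings are narrow and the spin bundles have no holomorphic sections, $\Omega$ represents the Euler class of the real Witten bundle.
\end{enumerate}
\end{thm}

Items (a) and (b) are equalities of forms. They are the boundary conditions that give meaning to the integral of $\Omega$. For odd $n$ we will see that the relevant orientation lines cancel, so that we may define the \emph{open-closed potential}
\begin{equation}\label{eq:F}
F(s,t;\varepsilon)=\sum_{\text{connected types}}\varepsilon^{-e(\Sigma)}\int_{\hM}\Omega\bigl(s,\dots,s;t(\psi),\dots,t(\psi)\bigr).
\end{equation}
Here $e(\Sigma)$ is the Euler characteristic, $s$ is a general element of the parity shift $\Pi A$, and $t(\psi)=\sum_d t_d\psi^d$ with $t_d\in H$. For even $n$ one first passes to the stabilization $(W+x_{n+1}^2,G\times\mu_2)$. Let $\Delta=\frac12\eta(\partial_s,\partial_s)$, and let $\partial_{\ch}$ be the derivative in $t_0$ in the direction $\ch$.

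\begin{thm}\label{thm:B}
Let $n$ be odd. Then $(\Delta+\partial_{\ch})e^F=0$. The potentials obtained from two sets of auxiliary choices are joined by a family of solutions $F_\nu$ with
\begin{equation}\label{eq:wall}
\partial_\nu e^{F_\nu}=\varepsilon(\Delta+\partial_{\ch})\bigl(\Phi_\nu e^{F_\nu}\bigr),\qquad \Phi_\nu\in\varepsilon^{-2}\R[[\varepsilon,t]]+\varepsilon^{-1}\R[[\varepsilon,s,t]]\ \text{ odd}.
\end{equation}
Suppose that $\ch=0$, as holds for Fermat polynomials, and set the odd variables to zero. Then the volume form $e^F ds$ is independent of the choices up to a formal change of the variables $s$ over $\R[[\varepsilon,t]]$.
\end{thm}

This is an all-genus analogue of the volume-preserving wall-crossing found in \cite{GKT2}. For every $n$, the disks without internal marked points make $A$ a cyclic $A_\infty$-algebra. Our mirror theorem computes it for Fermat polynomials. We write $(W^T,G^T)$ for the Berglund-H\"ubsch dual pair; here $W^T=W$.

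\begin{thm}\label{thm:C}
Let $W=x_1^{r_1}+\dots+x_n^{r_n}$, let $G$ be any admissible group, and let $M$ be the tensor product of the matrix factorizations $\bigl(x_j^{\lfloor r_j/2\rfloor},x_j^{\lceil r_j/2\rceil}\bigr)$.
\begin{enumerate}[(a)]
\item The $A_\infty$-algebra $A\otimes\C$ is a minimal model of the endomorphism algebra of $\bigoplus_c M\otimes c$ in $\MF_{G^T}(W^T)$, where $c$ runs over the characters of $G^T$. Hence $A\otimes \C$ is Morita equivalent to $\MF_{G^T}(W^T)$.
\item Up to a non-zero scalar, its cyclic structure is the Calabi-Yau structure induced by the unique homogeneous lift of the Kapustin-Li trace of $W^T$.
\item In every genus, the class of $\Omega$ on the moduli space of smooth bordered surfaces without internal markings is the ribbon graph class of this Calabi-Yau category.
\end{enumerate}
\end{thm}

The construction rests on one identity. If $u$ is a section of the spin bundles that is real along the boundary, then the one-form $W(u)$ is real there too. The boundary therefore drops out of the imaginary part of Stokes' formula for $W(u)$. This gives the a priori bound needed to integrate a Thom form over a finite-dimensional model of the Witten equation. At a broad node, the jump of $u$ is treated as one more obstruction coordinate, and the same bound lets us cut the node by an explicit homotopy.

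For closed surfaces, this use of Stokes' formula goes back to Witten \cite{Wit}, and it underlies the cosection constructions \cite{CLL,KL2}. Gradings are taken from \cite{BCT1}, and outer collars from \cite{FOOO2}. Hirschi and Hugtenburg \cite{HH} use Thom forms to build an open-closed field theory for Lagrangians in symplectic manifolds. The algebraic framework of Theorem \ref{thm:B} is that of open-closed string field theory, see \cite{HVZ}, and the $B$-model in Theorem \ref{thm:C}(c) is Costello's \cite{Cos1}. Other categories attached to Landau-Ginzburg $A$-models appear in \cite{FJY,CCJ}, and mirror symmetry for the Fukaya-Seidel category of a Fermat polynomial is proved in \cite{FU}. For the quintic, $M$ occurs as the mirror of the real locus in the work of Morrison and Walcher \cite{MW}.

Some comparisons are not made here. We allow all boundary twists and do not impose the positivity and forgetful conditions of \cite{BCT2,GKT2}, so we do not claim that our numbers equal theirs. We do not compare our closed classes with those of \cite{FJR} in broad sectors, and Theorem \ref{thm:C} does not address internal insertions.

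Section \ref{sec:states} defines the state spaces, and Section \ref{sec:moduli} the moduli spaces and their orientations. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:form}, \ref{sec:inv} and \ref{sec:mirror}.

\section{The state spaces of a real Landau-Ginzburg model}\label{sec:states}

Throughout, $W\in\R[x_1,\dots,x_n]$ has degree $1$ for weights $q_j\in(0,\frac12]$, its only complex critical point is $0$, and its group $G_W$ of diagonal symmetries is finite. Let $\Gamma_W$ be the group of invertible diagonal matrices $\gamma$ with $W\circ\gamma=\chi(\gamma)W$ for a scalar $\chi(\gamma)$. Put $\zeta=\operatorname{diag}(e^{\pi\ii q_j})$, so that $\chi(\zeta)=-1$. We fix an \emph{admissible} subgroup $G\subseteq G_W$, that is, one containing $\zeta^2$. Let $\Gamma\subseteq\Gamma_W$ be generated by $G$ and the matrices $\operatorname{diag}(e^{q_jz})$, $z\in\C$. Elements of $\Gamma_W/\Gamma=G_W/G$ are called \emph{colours}.

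The orientation line $\ori(Y)$ of a real vector space has parity $\dim Y$, and all signs follow the Koszul rule.

A \emph{real pair} $(V,w)$ is a real vector space with positively weighted coordinates, together with a quasi-homogeneous polynomial that has no critical point outside $0$. We allow $V=0$. Let $\cA(V,w)$ be the complex of smooth forms on $V$ on whose support $w$ is bounded below, and let $H(V,w)$ be its cohomology.

\begin{lem}\label{lem:TS}
\begin{enumerate}[(a)]
\item We have $H(V,w)=H^*(V,\{w<0\};\R)$, and this space is finite-dimensional.
\item The product $H(V_1,w_1)\otimes H(V_2,w_2)\to H(V_1\times V_2,w_1+w_2)$ is an isomorphism.
\item The class of the diagonal in $H(V,w)\otimes H(V,-w)\otimes\ori(V)$ is non-degenerate.
\end{enumerate}
\end{lem}

\begin{proof}
The cohomology is the direct limit of the groups $H^*(V,\{w<-C\})$. The expanding weighted scaling preserves $\{w<-C\}$ and $\{w<0\}$, and pushes every compact subset of the second set into the first. So the inclusion is a homotopy equivalence. By Euler's identity, $0$ is a regular value of $w$ on the unit sphere $S$. Thus $S_\pm=S\cap\{\pm w>0\}$ are the interiors of two compact manifolds with common boundary. Since $\{w<0\}\simeq S_-$, this proves (a).

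For (b), consider $U_i=\{w_i<0\}$ and $U=\{w_1+w_2<0\}$ in $V_1\times V_2$. Then $U_1\cap U_2\subseteq U\subseteq U_1\cup U_2$. Scaling the $i$th factor shows that $U\cap U_i\to U_i$ is a homotopy equivalence. By Mayer-Vietoris, $U$ has the cohomology of $U_1\cup U_2$, and the relative K\"unneth formula applies.

For (c), the homology groups dual to $H(V,w)$ and $H(V,-w)$ are spanned by weighted cones over reduced cycles in $S_-$ and $S_+$. A product of two such cones is a cycle relative to $\{w(v)-w(v')<0\}$. It meets the diagonal only at $0$, with multiplicity the linking number of the two cycles. The linking pairing is perfect by Alexander duality.
\end{proof}

\begin{definition}
A \emph{boundary sector} is a pair $(c,\gamma)$ of a colour and an element $\gamma\in\Gamma_W$ with $\chi(\gamma)=-1$. Its \emph{opposite} is $(\gamma c,\gamma^{-1})$. Write $\gamma=\operatorname{diag}(e^{\pi\ii\varphi_j})$ with $\varphi_j\in[0,2)$. Put $V_\gamma=\R^n\cap\gamma\R^n$, and let $o_\gamma$ be the tensor product of one trivial odd line for each $j$ with $\varphi_j\ge1$. The \emph{state spaces} are
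\[
A=\bigoplus_{(c,\gamma)}H(V_\gamma,W)\otimes o_\gamma^{-1},\qquad H=\bigoplus_{h\in G}H(\Fix h,2\Re W)^G .
\]
A sector is \emph{narrow} if $V_\gamma=0$, respectively $\Fix h=0$, and \emph{broad} otherwise.
\end{definition}

These are real pairs, since $V_\gamma$ is the real locus of $\Fix\gamma^2$, and $W$ has an isolated critical point on the fixed locus of any diagonal symmetry. The space $H$ is the FJRW state space with real coefficients. The group $H(\Fix h,2\Re W)$ lies in degree $\dim_\C\Fix h$. We choose closed representatives for all classes, linearly in each sector, and $G_W$-equivariantly in the case of $H$.

\begin{ex}\label{ex:rspin}
For $(x^r,\mu_r)$ the boundary sectors have $\varphi=(2k+1)/r$ with $0\le k<r$. If $2k+1=r$, then $V_\gamma=\R$ and $H(\R,x^r)=0$. All other sectors are narrow and contribute one generator $\sigma_k$. Its parity $p_k\in\{0,1\}$ and its \emph{twist} $a_k\in\{0,\dots,r-2\}$ are determined by $2k=a_k+rp_k$. The boundary points used in \cite{BCT2,GKT1} are those of type $\sigma_{r-1}$.
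\end{ex}

To each kind of node we attach a real pair $(X,w)$ and a linear surjection $\kappa\colon X\to Y$, called the \emph{jump}:
\[
\begin{array}{l|c|c|c|c}
 & X & Y & \kappa & w\\ \hline
\text{boundary node} & V_\gamma\times V_\gamma & V_\gamma & v-\gamma v' & W(v)+W(v')\\
\text{contracted boundary} & \C^n & \R^n & \Im v & -2\Im W(v)\\
\text{internal node} & \Fix h\times\Fix h & \Fix h & v-\zeta v' & 2\Re\bigl(W(v)+W(v')\bigr)
\end{array}
\]
In each case $w$ vanishes on $\ker\kappa$, so there is a class $[\ker\kappa]\in H(X,w)\otimes\ori(Y)$. By Lemma \ref{lem:TS}, the first row gives a non-degenerate copairing $\eta$ between opposite sectors of $A$; its signs are fixed by Lemma \ref{lem:or} below. The $G\times G$-invariant part of the class in the third row is the copairing of $H$. The second row gives
\[
\ch=\sum_{\iota\in\Gamma_W,\ \chi(\iota)=\ii}\iota_*[\R^n]\in H .
\]
This class is $G_W$-invariant. For a Fermat polynomial it vanishes, because none of the basis forms $x^a dx$ of \cite[Proposition 2.1]{GKT1} is invariant.

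Integrating $dw$ along the perpendiculars to $\ker\kappa$ gives a polynomial map $g\colon X\to Y$ with $w=\langle g,\kappa\rangle$. It is compatible with direct sums and with orthogonal symmetries of the data. Fix once and for all an even smooth function $\beta\ge0$ with support in $[-1,1]$ and integral $1$, and let $\Theta(y)=\bigwedge_i\beta(y_i)dy_i$. This is a Thom form on a coordinate space, with values in its orientation line. Fix also a smooth $\rho\colon[0,1]\to[0,1]$ with $\rho(0)=0$ and $\rho=1$ on $[\frac12,1]$. The space
\[
\widehat X=\{(v,y,\ell)\in X\times Y\times[0,1]\mid \kappa(v)=\rho(\ell)y\}
\]
is a vector bundle over $[0,1]$. Its fibre is $\ker\kappa\times Y$ at $\ell=0$ and $X$ for $\ell\ge\frac12$.

\begin{lem}\label{lem:prop}
Let $\xi\in\cA(X,w)\otimes\ori(Y)$ represent $[\ker\kappa]$. There is a closed form $K$ on $\widehat X$ that equals $\Theta(y-\rho g)$ for $\ell\le\frac12$, restricts to $\xi$ at $\ell=1$, and has $w$ bounded below on its support.
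\end{lem}

\begin{proof}
On $\widehat X$ we have $w=\langle\rho g,y\rangle\ge-\frac14|y-\rho g|^2$, so $\Theta(y-\rho g)$ has the required support. For $\ell\ge\frac12$ this form is $\Theta(\kappa-g)$. For $\nu\in[0,1]$ the map $\kappa-\nu g$ has no zero on $\{w<0\}$, since $w=\nu|g|^2$ at a zero. Hence $\Theta(\kappa-g)$ represents $[\ker\kappa]$, and $\xi-\Theta(\kappa-g)=d\xi'$ in $\cA(X,w)\otimes\ori(Y)$. Take $K=\Theta(y-\rho g)+d(\rho'\xi')$, where $\rho'(\ell)$ vanishes on $[0,\frac12]$ and $\rho'(1)=1$.
\end{proof}

We call $K$ a \emph{propagator}. For a boundary node we take $\xi$ to be the chosen representative of $\eta$, and we average $K$ over the exchange of the two half-nodes. For a contracted boundary we take $\xi$ such that $\sum_\iota\iota_*\xi$ is the chosen representative of $\ch$. To find it, start from any representative, and correct it by $|G_W|^{-1}\iota^*$ of the discrepancy, which is exact and $G_W$-invariant.

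\section{Graded $W$-spin surfaces and their moduli}\label{sec:moduli}

A \emph{stable bordered surface} $\Sigma$ is a chosen half of a stable marked curve with an anti-holomorphic involution, as in \cite{Liu,BCT1}. It may be disconnected or have empty boundary. Boundary nodes and contracted boundaries are together called \emph{real nodes}.

\begin{definition}
Suppose that $\Sigma$ has no real nodes. A \emph{$W$-spin structure} is a principal $\Gamma$-bundle $P$ on the complement of the boundary marked points, with an isomorphism $\chi_*P\cong\omega_{\log}$. At internal special points it has the usual balanced and representable orbifold structure \cite{FJR,CLL}. A \emph{frame} over a non-zero covector is a lift of it to the induced $\Gamma_W$-bundle. A \emph{grading} is a continuous choice of frames over the positive covectors of $\partial\Sigma$, away from the marked points.
\end{definition}

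Let $L=\bigoplus_jL_j$ be the associated bundle with fibre $\C^n$. The grading gives it a real subbundle along $\partial\Sigma$. It also gives a colour to each boundary arc and each unmarked boundary circle.

At a boundary marked point choose a coordinate $z$ with $\Im z\ge0$. The grading of the arc $z>0$ continues to a frame $e^+$ over $dz/z$, and that of $z<0$ to a frame $e^-$ over $-dz/z$. So $e^-=\gamma e^+$ with $\chi(\gamma)=-1$. The sector of the point is $(c,\gamma)$, where $c$ is the colour of $e^+$.

All sections $u$ of $L$ below are real along $\partial\Sigma$, and are holomorphic and bounded near the special points, in frames over $dz/z$. At a boundary marked point $p$, Schwarz reflection shows that $u_j$ is $z^{\varphi_j-\lfloor\varphi_j\rfloor}e^+$ times a real holomorphic function. Hence $u$ has a value $\ev_pu\in V_\gamma$, and we put $w_p=W(\ev_pu)$. At an internal point $p$ with monodromy $h$, we use a frame in $P$. We get a value $\ev_pu\in\Fix h$, defined up to $G$, and we put $w_p=2\Re W(\ev_pu)$.

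A graded $W$-spin surface with real nodes is by definition one without them, together with a collection of data of two kinds:
\begin{enumerate}[(i)]
\item a pair of boundary marked points in opposite sectors, which is a boundary node;
\item an internal marked point with trivial monodromy and a frame over $\ii\,dz/z$, which is a contracted boundary.
\end{enumerate}
In case (ii) values are taken in the given frame. Sections are required to have jump zero at every node. To \emph{cut} a node is to replace it by the corresponding marked points. The function $w$ of the node is then the sum of their functions $w_p$.

\begin{prop}\label{prop:moduli}
The stable graded $W$-spin surfaces of a given topological type, with given numbers of unordered marked points, form a compact orbifold with corners $\M$. Its faces parametrize surfaces with a chosen real node, and cutting identifies them with the moduli spaces of surfaces with a datum \textup{(i)} or \textup{(ii)}. Locally, the double of the universal family and its bundles $L_j$ are restrictions to a real slice of a holomorphic family of orbicurves with line bundles.
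\end{prop}

\begin{proof}
The underlying bordered surfaces form a compact orbifold with corners \cite{Liu}. Away from special points, a graded $W$-spin structure is a finite covering of the bundle of non-zero covectors, with a section of the induced covering along the boundary. There are finitely many of these, and they extend uniquely in locally trivial families. At internal nodes we use the charts of the closed theory, whose moduli stack is smooth and proper \cite{FJR}, \cite[\S2]{CLL}.

We smooth a boundary node by $zz'=-e^{-R}$, identifying $e^\pm$ on one branch with $e^\mp$ on the other. We smooth a contracted boundary by removing $|z|<e^{-R}$, using the frame as the grading. Every graded structure on the smoothed surface arises in exactly one way from this procedure. Indeed, in the first case the neck is a strip, on which the structure is determined by a sector. In the second case it is an annulus, on which the grading trivializes the covering.

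Finally, reflection in the grading doubles the structure to a $\Gamma_W$-bundle on an orbicurve. We give the boundary special points stabilizers of order $|G_W|$. The real slices of the universal deformations of these doubles provide the smooth charts.
\end{proof}

For a bundle $L$ with real boundary conditions, let $\lambda(L)=\ori(\operatorname{coker}\dbar)\otimes\ori(\ker\dbar)^{-1}$, and put $\delta=\lambda(\mathcal O)$. Cutting a real node gives isomorphisms
\begin{equation}\label{eq:cut}
\lambda(L)=\lambda(L^{\mathrm{cut}})\otimes\ori(Y),\qquad \delta=\delta^{\mathrm{cut}}\otimes\mathfrak e,
\end{equation}
where $\mathfrak e$ is the orientation line of the jump of a function. The square $\delta^{\otimes2}$ is the line of the complexified operator. We trivialize it by the complex orientation, compatibly with disjoint unions and with \eqref{eq:cut}.

\begin{lem}\label{lem:or}
There are isomorphisms of local systems on $\M$
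\[
\lambda(L)\cong\delta^{\otimes n}\otimes\bigotimes_p o_{\gamma_p},\qquad \ori(T\M)\cong\delta\otimes\bigotimes_p\Pi\R,
\]
where $p$ runs over the boundary marked points. They are multiplicative under disjoint union. At a boundary node, the isomorphism $\ori(Y)\otimes o_\gamma\otimes o_{\gamma^{-1}}\cong\mathfrak e^{\otimes n}$ induced by \eqref{eq:cut} depends only on $\gamma$. At a contracted boundary, the induced isomorphism $\ori(Y)\cong\mathfrak e^{\otimes n}$ is independent of the surface. The same statements hold for $T\M$, with the normal line of the face in place of $Y$.
\end{lem}

\begin{proof}
It is enough to treat one line bundle $L$ on smooth surfaces. The isomorphism then extends over $\M$, as internal nodes occur in codimension two. Near a boundary marked point, $z^\varphi e^+$ is positive on both arcs. These sections generate an extension $L'$ of $L$ whose real subbundle is oriented. So $L'$ is isomorphic to $\mathcal O$ near $\partial\Sigma$, canonically up to homotopy. Pinching circles parallel to the boundary expresses $\lambda(L')\otimes\delta^{-1}$ through complex-linear operators on a closed surface. This gives a canonical isomorphism $\lambda(L')\cong\delta$, as in \cite[\S8.1]{FOOO1}. The bounded sections of $L$ are the sections of $L'$ with at most simple poles at the points where $\varphi\ge1$. Each such point contributes a line, which we orient using the arc $z>0$. This defines the first isomorphism.

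Near a contracted boundary the frame trivializes $L$ in the whole family. The comparison with $\mathcal O$ takes place away from the node, so it commutes with cutting.

On the neck of a smoothed boundary node, $z^\varphi e^+$ is a positive trivialization. It is a positive multiple of $z'^{-\varphi}e'^+$. Let $L''$ be the extension on the cut surface generated by these two sections at the half-nodes, and equal to $L'$ elsewhere. The bundle $L'$ on the smoothed surface is homotopic to the ordinary boundary connected sum of $L''$. Again the comparison with $\mathcal O$ commutes with this gluing. At the half-nodes, $L$, $L'$ and $L''$ differ by finitely many monomials in $z$ and $z'$, which depend only on $\varphi$. The linear gluing isomorphisms \cite[\S11]{Sei1} for $L$ and $L''$ differ by a shift of the exponential weight along the neck, which trades a monomial $z^a$ for $z'^{-a}$. The bundles $L'$ and $L''$ either agree or differ by twice a half-node, and their isomorphisms with $\delta$ are compared by moving that double point into the interior. All these comparisons are made inside the neck, so the result depends only on $\varphi$.

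For $T\M$, apply the same argument to $\omega_{\log}^{-1}$, which has $\varphi=1$ at each boundary point. It has no holomorphic sections. Its cokernel is the logarithmic tangent space of $\M$, in which the jump at a real node corresponds to $\partial/\partial R$.
\end{proof}

Thus $\eta$ is an even element of $A\otimes A\otimes\mathfrak e^{\otimes n}$, invariant under the exchange of the half-nodes. The exchange acts on $\mathfrak e$ by $-1$. So for odd $n$, the copairing is an odd graded symmetric element of $\Pi A\otimes\Pi A$.

\section{The open Witten form in all genera}\label{sec:form}

\begin{definition}
An \emph{obstruction datum} for a family of graded $W$-spin surfaces is given on small charts of the base by finite families $(f_i)_{i\in I}$ of smooth fibrewise $(0,1)$-forms. Each $f_i$ takes values in one summand $L_{j(i)}$ and vanishes near the boundary and the special points. On overlaps, the families agree locally up to reordering and insertion of zero forms.

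The datum is \emph{regular} if the following holds on the normalization of each fibre. If $\varpi$ is a bounded holomorphic section of $\omega_{\log}\otimes L^\vee$, real along the boundary, and $\Im\int f_i\wedge\varpi=0$ for all $i$, then $\varpi=0$.
\end{definition}

By Serre duality, regularity says that the $f_i$ span over $\R$ the cokernel of $\dbar$ on sections vanishing at all special points. By semicontinuity on each partial normalization, this is an open condition. Obstruction data can be multiplied by functions and united, and the union of a regular datum with any other is regular.

Regular data exist on $\M$. Choose a regular family at one point, extend it to a chart, add its translates under the isotropy group, and multiply by an invariant cutoff function. By compactness, a finite union of such data is regular everywhere.

Given a regular datum, define
\[
E=\Bigl\{(u,y)\Bigm| y\in\R^I,\ \dbar u=\sum_iy_if_i\Bigr\},\qquad b_i(u)=\frac1\pi\Im\int_\Sigma f_i\wedge\partial_{j(i)}W(u).
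\]
The equation $y=b(u)$ on $E$ is our model of the Witten equation.

\begin{lem}\label{lem:key}
The space $E$ is a smooth vector bundle, $b$ is smooth, and evaluation at all the marked points is fibrewise surjective. Moreover:
\begin{enumerate}[(a)]
\item $\langle y,b\rangle+\sum_pw_p=0$ on $E$, where $p$ runs over the marked points;
\item the map $(y,b)\colon E\to\R^I\times\R^I$ is proper over compact subsets of the base.
\end{enumerate}
\end{lem}

\begin{proof}
Work on the doubled family of Proposition \ref{prop:moduli}, with projection $\pi$. Locally choose a real divisor $D$ of non-special points with $R^1\pi_*L(D)=0$. Then $\pi_*L(D)$ is a vector bundle, and a Cauchy kernel solves $\dbar u_i=f_i$ in $L(D)$, smoothly in the parameters. So $E$ is the kernel of the map from $\R^I\oplus(\pi_*L(D))_\R$ to the real polar parts along $D$. By regularity this map is onto, even when it is combined with evaluation. The $f_i$ vanish near the nodes, so $b$ is smooth.

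For (a), we have $d(W(u))=\sum_j\dbar u_j\wedge\partial_jW(u)$. Apply Stokes' theorem after removing small disks and half-disks around the special points of the normalization. The boundary arcs contribute a real number. In the limit, a semicircle contributes $-\pi\ii\, W(\ev_pu)$ and a circle contributes $-2\pi\ii\, W(\ev_pu)$. Take imaginary parts. The nodes contribute nothing, because $w$ vanishes on $\ker\kappa$.

For (b), give $u_j$ the weight $q_j$ and $y_i$ the weight $q_{j(i)}$. Then $b_i$ is homogeneous of weight $1-q_{j(i)}>0$. So it suffices to show that $(y,b)$ vanishes only on the zero section. If $y=0$, then $u$ is holomorphic, and $dW(u)=(\partial_jW(u))_j$ is a bounded real holomorphic section of $\omega_{\log}\otimes L^\vee$. If also $b=0$, this section vanishes by regularity. Since $0$ is the only critical point of $W$, we get $u=0$.
\end{proof}

The \emph{collared moduli space} $\hM$ parametrizes surfaces in $\M$ together with a length $\ell_e\in[0,1]$ for each real node $e$. It is a union of pieces. A piece parametrizes surfaces with a chosen set $T$ of real nodes and lengths in $[0,1]^T$, and the pieces are glued along the loci $\ell_e=0$. A form on $\hM$ is a collection of smooth forms on the pieces whose restrictions to these loci agree. De Rham's and Stokes' theorems hold for such forms. The space $\hM$ is homeomorphic to $\M$. Its faces are the loci $\ell_e=1$, and they are the collared moduli spaces of the cut surfaces with a datum (i) or (ii).

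Choose a regular obstruction datum on each moduli space of connected surfaces. No compatibility between these choices is needed. On a disconnected surface use the union. On a piece of $\hM$ and for $S\subseteq T$, let $f^S$ be the datum of the surface cut at $S$. We use the datum
\begin{equation}\label{eq:interp}
\bigcup_{S\subseteq T}\rho_Sf^S,\qquad \rho_S=\prod_{e\in S}\rho(\ell_e)\prod_{e\in T\setminus S}\bigl(1-\rho(\ell_e)\bigr).
\end{equation}
It is regular because $\sum_S\rho_S=1$. Form the bundle $E$ for this datum on the surface cut at $T$, and put
\[
\widehat E=\bigl\{(u,y,(y_e)_{e\in T})\bigm|(u,y)\in E,\ \kappa_e(u)=\rho(\ell_e)y_e\bigr\}.
\]
This is a vector bundle, by the surjectivity of evaluation, and it maps to the space $\widehat X_e$ of each $e\in T$.

\begin{definition}
Given an insertion at each marked point $p$, with chosen representative $\alpha_p$, the \emph{open Witten form} is the fibre integral
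\begin{equation}\label{eq:Omega}
\Omega=\int_{\widehat E/\hM}\Theta(y-b)\wedge\bigwedge_{e\in T}K_e\wedge\bigwedge_p\ev_p^*\alpha_p .
\end{equation}
\end{definition}

The operator with kernel $\widehat E$ is a stabilization of $u\mapsto(\dbar u,(\kappa_e(u))_e)$ by $\R^I\oplus\bigoplus_eY_e$. So \eqref{eq:Omega} has values in $\lambda(L)$ and degree $\sum_p\deg\alpha_p-\operatorname{ind}_\R L$. After tensoring with the lines $o_\gamma^{-1}$ in $A$, Lemma \ref{lem:or} makes it a form with values in $\delta^{\otimes n}$.

\begin{proof}[Proof of Theorem \ref{thm:A}(a)--(d)]
We first show that the support of the integrand is proper over the base. Work over a compact part of a chart. On the support, $|y-b|\le C$, and the functions $w$ of all marked points and of all nodes in $T$ are bounded below. Lemma \ref{lem:key}(a) on the cut surface gives
\begin{equation}\label{eq:bound}
|y|^2=\langle y,y-b\rangle+\langle y,b\rangle\le C|y|+C'.
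\end{equation}
So $y$ and $b$ are bounded, and $u$ is bounded by Lemma \ref{lem:key}(b). Each $y_e$ is bounded too: it stays within a fixed distance of $\rho g$ when $\ell_e\le\frac12$, and it equals $\kappa_e(u)$ otherwise. The integrand is closed, so $\Omega$ is a smooth closed form on the chart.

If some $f_i$ is zero, then $b_i=0$, and $\widehat E$ has a free factor $\R$ over which $\beta(y_i)dy_i$ integrates to $1$. Hence $\Omega$ is independent of the chart. At $\ell_e=0$ the terms of \eqref{eq:interp} with $e\in S$ vanish, $u$ has no jump at $e$, and $K_e=\Theta(y_e)$ integrates to $1$. So the forms on adjacent pieces agree. Equivariance holds because the marked points were not ordered. For a disjoint union, summing out the nodes of the other components in \eqref{eq:interp} is to be understood: we apply \eqref{eq:interp} to each connected component separately, as made precise in the next paragraph.

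We need the datum at $\ell_e=1$ to be exactly that of the cut surface. To arrange this, we merge identical terms in \eqref{eq:interp}. Each $f^S$ is a union of data $f^{\Sigma'}$, one for each connected component $\Sigma'$ of the surface cut at $S$. We let each such $\Sigma'$, with its own set of cut nodes, occur only once, with coefficient the sum of the $\rho_S$ over all $S$ that produce it. This coefficient is
\[
\prod_{e\text{ cut, meeting }\Sigma'}\rho(\ell_e)\prod_{e\in T\text{ a node of }\Sigma'}\bigl(1-\rho(\ell_e)\bigr).
\]
From now on \eqref{eq:interp} means this merged datum; the preceding arguments apply to it unchanged. The datum of a disjoint union is then the union of the data, so $\Omega$ is multiplicative by Fubini's theorem.

At $\ell_e=1$ only the terms in which $e$ is cut remain, with the coefficients they have for the cut surface, and $K_e=\xi$. This proves (a). The datum does not depend on the frame of a cut contracted boundary, so summing over frames proves (b).

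For (c), treat the internal node as a further element of $T$. Use a propagator averaged over the diagonal action of $G$. We obtain a closed form on the product of the nodal locus with $[0,1]$. It restricts to $\Omega$ at one end, and to the form of the cut surface with $\xi$ inserted at the other. Averaging over the gluings replaces $\xi$ by its $G\times G$-invariant part, which proves (c).

For (d), note that \eqref{eq:Omega} also makes sense when $\R^I$ is replaced by a Euclidean vector bundle, split according to $j$ and mapping to $(0,1)$-forms, with any Thom form. When the markings are narrow it is enough that this bundle surject onto $H^1(L)$, because $dW(u)$ then lies in $H^0(\omega\otimes L^\vee)$ for holomorphic $u$. Interpolating in a direct sum shows that the class of $\Omega$ does not depend on the bundle.

Take a resolution $0\to L\to\mathcal F^0\to\mathcal F^1\to0$ by $\pi$-acyclic vector bundles on the universal curve, split according to $j$. Choose a smooth splitting that is fibrewise holomorphic near the special points. Applying $\dbar$ to it makes $\pi_*\mathcal F^1$ such an obstruction bundle, with $E\cong\pi_*\mathcal F^0$ and with $y$ the differential. So $\Omega$ represents the localized Euler class of $y-b$, pushed forward to $\M$. Since $\langle y,b\rangle=0$, the graphs of $y/\nu$ and $b$ meet only over the zero section, for all $\nu\in(0,1]$. As $\nu\to0$, the first graph converges to the normal cone of $\{y=0\}$. On $\{y=0\}$, the section $b$ is dual to the imaginary part of the cosection $f\mapsto\frac1\pi\int f\wedge dW(u)$, so the cosection is non-zero on $b$ away from the zero section. The intersection of the normal cone with the graph of such a section is the cosection localized virtual class \cite[Appendix]{KL1}. That class is the FJRW class by the comparison theorem of \cite{CLL}.
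\end{proof}

Suppose now that $L$ has no non-zero holomorphic sections on the surfaces used to define $E$. Then $\cW=\operatorname{coker}\dbar$ is a vector bundle, the \emph{real Witten bundle}. Up to duality it is the bundle of \cite{BCT1,GKT2}. The next lemma, applied to the piece $T=\emptyset$, proves Theorem \ref{thm:A}(e).

\begin{lem}\label{lem:concave}
In this situation, replacing $b$ by $\nu b$ in \eqref{eq:Omega} defines a closed form on the product of the base with $[0,1]$. If the marked points and the nodes in $T$ are narrow, its value at $\nu=0$ is the pull-back by the zero section of a Thom form $\tau$ on $\cW$, namely the push-forward of $\Theta$ along $\R^I\to\cW$.
\end{lem}

\begin{proof}
The estimate \eqref{eq:bound} holds with $\nu b$ in place of $b$, and $y$ now determines $u$ linearly. So the supports remain proper. In the narrow case $\widehat E$ is the kernel of $\R^I\to\cW$.
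\end{proof}

\section{Open invariants and wall-crossing}\label{sec:inv}

On each moduli space of connected surfaces with one chosen internal marked point, choose a unitary connection on the cotangent line. On the collars use $\sum_S\rho_S\nabla^S$, in the notation of \eqref{eq:interp}. The Chern forms $\psi_p$ restrict on each face to those of the cut surface.

Let $n$ be odd. Then $\delta^{\otimes n}\cong\delta$. By Lemma \ref{lem:or}, $\Omega$ with insertions from $\Pi A$ has values in $\ori(T\M)$. So \eqref{eq:F} is a well-defined even series. No factorials appear in it, because the marked points are unordered. Give $s$, $t$ and $\varepsilon$ the weights $1$, $2$ and $2$. Stability says that each term of $F$ has positive weight, and there are finitely many terms of each weight. Hence $e^F$ is defined. It is the same sum as \eqref{eq:F}, taken over possibly disconnected surfaces.

\begin{proof}[Proof of Theorem \ref{thm:B}]
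The integrand is closed, so its integral over $\partial\hM$ is zero. Sum this over all types, connected or not. By Proposition \ref{prop:moduli}, the faces correspond to stable surfaces with a chosen datum (i) or (ii). In both cases, cutting raises the Euler characteristic by one. By Theorem \ref{thm:A}(a) the faces of the first kind contribute $\varepsilon\Delta e^F$, and by (b) those of the second kind contribute $\varepsilon\partial_{\ch}e^F$. By Lemma \ref{lem:or} the signs do not depend on the surface, and we absorb them in $\eta$ and $\ch$. This proves the master equation.

Two sets of choices are joined by a family over $\nu\in[0,1]$, as follows. Use the obstruction data $(1-\nu)f^0\cup\nu f^1$ and the connections $(1-\nu)\nabla^0+\nu\nabla^1$. If two representatives differ by $\alpha^1-\alpha^0=d\alpha'$, use $\alpha^0+d(\nu\alpha')$. Interpolate the form $\xi$ of a contracted boundary in the same way, and correct it as after Lemma \ref{lem:prop}.

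The propagator is now prescribed for $\ell\le\frac12$ and on the boundary of the square $[\frac12,1]\times[0,1]$. There it is a closed form with values in $\cA(X,w)\otimes\ori(Y)$. It extends to a closed form over the square exactly when its integral around the boundary vanishes in $H^{\dim Y-1}(X,w)$. For a contracted boundary this group is zero. For a boundary node, Lemma \ref{lem:TS}(b) lets us cancel the obstruction by replacing $\eta$ with $\eta+d\nu\,\eta'$ on the side $\ell=1$, for some $\eta'\in A\otimes A$. We symmetrize as before. This part of the proof is valid for every $n$, and it shows that the cohomology class of $\Omega$ is independent of the choices.

Integrating the resulting forms on $\hM\times[0,1]$ over the connected moduli spaces gives $F_\nu+d\nu\,\Phi'_\nu$. Like $F$, the series $\Phi'_\nu$ has positive weight and lies in the space displayed in \eqref{eq:wall}. Absorbing signs in $\Phi'_\nu$ and $\eta'$, Stokes' theorem along the fibres reads
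\[
\partial_\nu e^{F_\nu}=\varepsilon(\Delta+\partial_{\ch})\bigl(\Phi'_\nu e^{F_\nu}\bigr)+\tfrac{\varepsilon}{2}\,\eta'(\partial_s,\partial_s)e^{F_\nu}.
\]
Since $\eta$ is non-degenerate, there is an odd linear vector field $Z$ on $\Pi A$ with $[\Delta,Z]=\frac12\eta'(\partial_s,\partial_s)$. Also $[\partial_{\ch},Z]=0$. By the master equation, the last term equals $\varepsilon(\Delta+\partial_{\ch})(Ze^{F_\nu})$. So \eqref{eq:wall} holds with $\Phi_\nu=\Phi'_\nu+ZF_\nu$.

Finally let $\ch=0$, and write $\Delta=\sum_a\partial_{s_a}\partial_{s_a^*}$ with $s_a$ even and $s_a^*$ odd. When all odd variables are zero, $\Phi_\nu$ vanishes, and \eqref{eq:wall} becomes
\[
\partial_\nu e^{F_\nu}=\sum_a\partial_{s_a}\bigl(v_ae^{F_\nu}\bigr),\qquad v_a=\varepsilon\,\partial_{s_a^*}\Phi_\nu\in\R[[\varepsilon,s,t]].
\]
Thus $e^{F_\nu}ds$ evolves by the Lie derivative along $\sum_av_a\partial_{s_a}$. Each $v_a$ has weight at least $2$, so this vector field has a formal flow.
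\end{proof}

For the rest of the paper $n$ is arbitrary, and there are no internal marked points.

\begin{prop}\label{prop:Ainf}
The integrals of $\Omega$ over the moduli spaces of disks make $A$ a cyclic $A_\infty$-algebra with $m_1=0$. It is graded by $G_W$, the sector $(c,\zeta h)$ having degree $h$. It is independent of the choices up to $A_\infty$-isomorphism, and up to cyclic isomorphism if all broad sectors of $A$ vanish.
\end{prop}

\begin{proof}
View a disk with $d+1$ boundary points as the upper half-plane, with one point, the root, at infinity. The gradings of the arcs are constant frames over $dz$. A point lies in a sector $(c,\zeta h)$ when the frame on its left is $h$ times the frame on its right. So inputs of degrees $h_1,\dots,h_d$ with matching colours determine a unique graded structure, without automorphisms. Its root has $\gamma=(\zeta h_1\cdots h_d)^{-1}$. The moduli space is the collared associahedron $\mathcal K_d$.

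Contract the root with $\eta$. The line $\delta\otimes\mathfrak e$ is trivialized by evaluating constant functions at the root, compatibly with the grafting of disks. We obtain even closed forms $\omega_d$ on $\mathcal K_d$ with values in $\operatorname{Hom}(A^{\otimes d},A)$. By Theorem \ref{thm:A}(a), they restrict on each face to the corresponding composition. Hence $A$ is an algebra over the operad of chains on $\mathcal K$, and the maps $m_d=\int_{\mathcal K_d}\omega_d$ satisfy the $A_\infty$-relations. They are cyclic because $\Omega$ does not depend on the choice of a root.

The family of choices constructed above gives an $A_\infty$-structure on $\Omega^*([0,1])\otimes A$. Such a pseudo-isotopy integrates to an isomorphism, which is cyclic if the pairing is constant \cite{Fuk}. If the broad sectors vanish, then $\eta'=0$ for degree reasons.
\end{proof}

A cyclic $A_\infty$-algebra assigns a multilinear form to each ribbon graph with legs: place the cyclic tensors $\langle m_d(\cdots),\cdot\rangle$ at the vertices and contract with $\eta$ along the edges. This cocycle defines the \emph{ribbon graph class} on the moduli space of smooth bordered surfaces, with coefficients in $\delta^{\otimes n}$ \cite{Cos1}.

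\begin{prop}\label{prop:ribbon}
For every real $(W,G)$ and every genus, the class of $\Omega$ on smooth bordered surfaces, summed over graded $W$-spin structures, is the ribbon graph class of $A$.
\end{prop}

\begin{proof}
Consider the moduli space of bordered surfaces that have at most boundary nodes. It is homotopy equivalent to its interior. By \cite{Cos2}, it is also homotopy equivalent, as an orbispace, to the locus where all irreducible components are disks. This locus is a cell complex, whose cells are products of associahedra indexed by ribbon graphs. In the collared space these cells lie at $\ell_e=1$. By Theorem \ref{thm:A}(a), the integral of $\Omega$ over a cell is the contraction just described.
\end{proof}

\section{Open Landau-Ginzburg mirror symmetry for Fermat polynomials}\label{sec:mirror}

We now work over $\C$, and begin with $(x^r,\mu_r)$. Put $m=\lfloor r/2\rfloor$. Define an algebra, graded by twist and parity, by
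\[
Q=\begin{cases}\C[\theta]/(\theta^{r-1}), & r\text{ odd},\\ \C[x,\theta]/(x^m,\theta^2+1), & r\text{ even}.\end{cases}
\]
Here $x$ is even of twist $2$, and $\theta$ is odd of twist $r-2m$. Call an $A_\infty$-structure \emph{homogeneous} if $m_d$ has parity $d$ and lowers the twist by $r(d-2)$. By Example \ref{ex:rspin}, twist and parity determine the $\mu_r$-degree.

\begin{lem}\label{lem:Q}
Both $A$ and the minimal model of $\End M$ are homogeneous $A_\infty$-structures on the algebra $Q$.
\end{lem}

\begin{proof}
Take inputs of twists $a_1,\dots,a_d$ at points $z_1,\dots,z_d\in\R$. Write $\sum a_i=a+rN$ with $0\le a<r$. In a frame over $dz$, a bounded holomorphic section is $\prod(z-z_i)^{a_i/r}$ times a polynomial, and it must be $O(|z|^{-1/r})$ at infinity. So the polynomial has degree at most $-1-N$. Hence there are no sections, and $\cW$ has rank $N$. The output has twist $a$, and $\dim\mathcal K_d=d-2$, so the structure is homogeneous.

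For $d=2$, Lemma \ref{lem:concave} gives $\sigma_k\sigma_l=\pm\sigma_{k+l}$ if $a_k+a_l\le r-2$. Otherwise the product is zero. In particular $\pm\sigma_0$ is a unit. For odd $r$, the element $\theta=\sigma_{m+1}$ identifies $A$ with $Q$. For even $r$, let $\theta$ be a multiple of $\sigma_m$ with square $-1$, and let $x=\sigma_1$ if $m\ge2$. Then $x\theta=\pm\theta x$. The trace is non-zero on $x^{m-1}\theta$, and by cyclicity it takes the same value on $x^{m-2}\theta x$. So the sign is $+$.

Write $M=\C[x]\otimes\Lambda(\xi)$, with differential $x^m\partial_\xi+x^{r-m}\xi$. Giving $x$ the twist $2$ and $\xi$ the twist $2m-r$, the differential has twist $r$. The cohomology of $\End M$ has basis $x^i$, $x^i\theta$ for $0\le i<m$, where $\theta=\partial_\xi-x^{r-2m}\xi$. Since $\theta^2=-x^{r-2m}$, this algebra is $Q$.
\end{proof}

\begin{lem}\label{lem:classify}
For $r=2$, every minimal homogeneous $A_\infty$-structure on $Q$ is formal. For $r\ge3$, such a structure is determined up to isomorphism by one Hochschild class, with three inputs if $r$ is odd and four if $r$ is even. All structures with non-zero class are isomorphic, and the class of $\End M$ is non-zero.
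\end{lem}

\begin{proof}
We compute the Hochschild classes with $d\ge3$ inputs and parity $d$ that lower the twist by $r(d-2)$. Let $r$ be odd. The minimal bimodule resolution of $Q$ has one generator in each degree. Its twist is $j(r-1)$ in degree $2j$, and $j(r-1)+1$ in degree $2j+1$. A cochain must send it to an element of twist $2r-j(r+1)$ or $(1-j)(r+1)$, respectively. This is zero for $d=3$ and negative for $d>3$.

Let $r$ be even. The factor $\C[\theta]/(\theta^2+1)$ is a separable superalgebra with supercentre $\C$, so it can be discarded. This settles $r=2$. What remains is even, which forces $d=2j$. The generator then has twist $jr$, and it is sent to twist $(2-j)r$. This is zero for $d=4$ and negative for $d>4$.

So only one of the groups can be non-zero, and it has dimension at most one. The order-by-order argument of \cite[\S3]{Sei2} shows that a structure is determined by its class in that group, and is formal if the class is zero. Rescaling by the twist grading permutes the non-zero classes transitively.

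For an isolated hypersurface singularity, every non-zero matrix factorization split-generates the category \cite{Tak}, and the category is homologically smooth \cite{Dyc}. So $\End M$ is smooth. For $r\ge3$ the algebra $Q$ is not smooth, since its simple module has an infinite-dimensional Ext algebra. Hence $\End M$ is not formal.
\end{proof}

It remains to compute one disk invariant for each $r$.

\begin{prop}\label{prop:nonzero}
For $r\ge3$, the Hochschild class of $A$ is non-zero.
\end{prop}

\begin{proof}
For odd $r$ we evaluate $m_3$ on $(\theta,\theta^{r-2},\theta)$. For even $r$ we show that $m_3=0$ and evaluate $m_4$ on $(x,x^{m-1},x,x^{m-1})$. Adjacent entries of these tuples multiply to zero, so a coboundary takes a nilpotent value on them. It therefore suffices to show that the coefficient of the unit is non-zero.

\emph{Even $r$.} All boundary sectors are narrow. The involution $(u,y)\mapsto(-u,-y)$ reverses $b$ and acts on $\lambda(L)$ by $(-1)^{\operatorname{rank}\cW}$. So $\Omega$ vanishes whenever $\cW$ has odd rank, throughout the homotopy of Lemma \ref{lem:concave}. In particular $m_3=0$.

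The coefficient we need is, up to sign, the integral of $\Omega$ over the pentagon of disks with twists $2,r-2,2,r-2,r-2$. Here $\cW$ has rank two. On each side, two adjacent marked points lie on a three-pointed disk, and their twists add up to at least $r$. So there $\cW=\cW'\oplus\cW''$ is a sum of two lines, which come from the three-pointed and the four-pointed disk. Thus $\Omega$ vanishes on the sides throughout the homotopy, and we may assume that $\Omega=0^*\tau$.

On a side we have $\tau=dp'\wedge dp''$. Here $p'$ and $p''$ are functions on the two lines, suitably oriented, that increase along each fibre from $-\frac12$ to $\frac12$. They are odd because $\beta$ is even. At a vertex, the line $\cW'$ of either adjacent side is the line $\cW''$ of the other.

Choose a section $\varsigma$ of $\cW$ that is very large along the boundary and lies in one of the two lines at each vertex. Then $\int\varsigma^*\tau$ is an integer. By Stokes' theorem, it differs from $\int0^*\tau$ by the integral of $\tau$ over the segments from $0$ to $\varsigma$ along the boundary. Over one side, $(p',p'')$ maps these segments to a sector of the square $[-\frac12,\frac12]^2$ that begins and ends on coordinate axes. Its signed area is a multiple of $\frac14$. The multiple is odd exactly when $\varsigma$ passes from $\cW'$ to $\cW''$, or the reverse, along that side. The names of the two lines are exchanged at each of the five vertices, so this happens on an odd number of sides. Hence
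\[
\int\Omega\in\tfrac14+\tfrac12\Z .
\]

\emph{Odd $r$.} We integrate over the interval of disks with twists $1,r-2,1,r-2$. Here $\cW$ is a line bundle. Both nodes have $\gamma=-1$, so
\[
\kappa=v+v',\qquad w=v^r+v'^r=\kappa g,\qquad g\ge0 .
\]
The state space of this sector is zero, so $K$ vanishes at $\ell=1$. The two components of a nodal disk have no sections, by the computation in Lemma \ref{lem:Q} with $a=r-1$. By Lemma \ref{lem:concave} and Stokes' theorem we may set $b=0$.

Let $B(y)=\int_{-\infty}^y\beta$. On $\widehat X$ write $K=dP$, with $P=B(y_e-\rho g)$ for $\ell\le\frac12$. For large $C$, the function $P$ is constant on the connected set $\{w<-C\}\times[\frac12,1]$. The constant is $0$, because $\kappa-g\le-2|w|^{1/2}$ there. As $P$ is constant at $\ell=1$, it vanishes there.

On the support of $\Theta(y)$ the values $v,v'$ are bounded. So for large $C'$, the difference $P-B(y_e-C'\ell)$ has compact support on that set, and it vanishes at $\ell=0$ and $\ell=1$. By Stokes' theorem we may replace $K$ by $\Theta(y_e-C'\ell)$. Over a collar, the cokernel of $\widehat E\to\R^I\oplus\R$ is a line bundle extending $\cW$, trivialized by the functional $\rho y_e-\kappa(u)$. The integrand is now the pull-back of a Thom form by a section that is very negative at both outer ends, in these trivializations. So the integral is $\pm1$ if the two trivializations give opposite orientations of $\cW$.

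The dual of $\cW$ is spanned by a real holomorphic section $\varpi$ of $\omega_{\log}\otimes L^{-1}$ that vanishes at the four marked points and nowhere else. On a nodal disk, Stokes' theorem gives
\[
\Im\int\dbar u\wedge\varpi=-\pi\varpi_0\,\kappa(u),
\]
where $\varpi_0$ is the value of $\varpi$ at the node. The sign of $\varpi_0$ is the sign of $\varpi$, relative to the grading, on the two arcs that run through the neck. All four marked points have $\varphi>1$. So the local generator $z^{\varphi-1}e^+$ changes sign at each of them. Its product with $\varpi$ is a non-vanishing real one-form, so $\varpi$ changes sign as well. The necks at the two ends of the interval are bounded by the two different pairs of opposite arcs. Hence $\varpi_0$ has opposite signs at the two ends, and the integral is $\pm1$.
\end{proof}

\begin{ex}
For $r=3$ we have $A=\C[\theta]/(\theta^2)$ and $m_3(x\theta,x\theta,x\theta)=\pm x^3$. Up to sign, this is the value at $\mathbf t=0$ of the potential of \cite{GKT1}.
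\end{ex}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For $n=1$, part (a) follows from Lemmas \ref{lem:Q} and \ref{lem:classify} and Proposition \ref{prop:nonzero}.

Next let $n$ be arbitrary and $G=G_W$. A graded $W$-spin disk is a disk with a graded $r_j$-spin structure for each $j$, and $A=\bigotimes_jA^{(j)}$. The broad sectors vanish, so by Proposition \ref{prop:Ainf} we may use any choices. Take the union of the rank one obstruction data and the product of the rank one propagators. By Fubini's theorem, $\omega_d=\bigwedge_j\omega_d^{(j)}$.

The external product of the forms $\omega^{(j)}_d$ makes $A$ an algebra over the operad of chains on $\mathcal K^n$. This operad is a resolution of the associative operad, and it receives two maps from the $A_\infty$ operad. The first uses the diagonal $\mathcal K\to\mathcal K^n$, and gives our structure on $A$. The second uses an algebraic diagonal of the $A_\infty$ operad followed by the Eilenberg-Zilber map, and gives the usual tensor product of the $A^{(j)}$. The $A_\infty$ operad is cofibrant, so the two maps are homotopic, and the two structures are isomorphic. The usual tensor product respects quasi-isomorphisms and extends that of dg algebras \cite{LOT}. Therefore $A\simeq\End M$. All these isomorphisms respect the $G_W$-degree and are homogeneous for the \emph{charge} $\sum_ja_j/r_j$, where $a_j$ is the twist in the $j$th factor.

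Now let $G$ be any admissible group. Identify $(e^{2\pi\ii k_j/r_j})_j\in G_W$ with the character by which the diagonal symmetries of $W^T$ act on $\prod_jx_j^{k_j}$. Then $G^T$ is the annihilator of $G$, and the colours are the characters of $G^T$. On disks, use the choices made for $G_W$, regardless of the colours. Then $A$ has one copy of the degree $h$ part of the $G_W$-algebra for each pair $(c,h)$. Its operations are those of the $G_W$-algebra when the colours match, and are zero otherwise. The endomorphism algebra of $\bigoplus_cM\otimes c$ is obtained from $\End M$ by the same rule. This gives the quasi-isomorphism in (a). The object $M$ split-generates $\MF(W^T)$, and every equivariant object is a summand of an induced one. So $\bigoplus_cM\otimes c$ split-generates $\MF_{G^T}(W^T)$.

For (b), the same rule reduces us to $G=G_W$. Our trace is supported on $\bigotimes_j\sigma_{r_j-1}$, which corresponds to $\bigotimes_jx_j^{m_j-1}\theta_j$. The Kapustin-Li trace \cite{KaLi} is homogeneous, and it is non-zero on that element. Indeed, if $D$ is the differential of a rank one factor, then $\operatorname{str}(\partial_xD\circ x^{m-1}\theta)=\pm rx^{r-2}$. So the two traces are proportional.

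The Hochschild homology of $\End M$ is $\operatorname{Jac}(W^T)\,dx$, concentrated in one parity \cite{Dyc}. So its cyclic cohomology consists of copies of the dual space, indexed by the powers of the periodicity operator. This operator has trivial $G_W$-degree and non-zero charge. The basis monomials of the Jacobian ring have distinct $G_W$-degrees. Hence each homogeneous piece of the cyclic cohomology has dimension at most one, and a homogeneous Calabi-Yau structure is determined by its trace. This proves (b).

Thus $A\otimes\C$ is a cyclic minimal model for a split-generator of the mirror category, and (c) follows from Proposition \ref{prop:ribbon}.
\end{proof}

\end{document}
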